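\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}

\newcommand{\ML}{\mathscr{M\!L}}
\newcommand{\PML}{\mathbb{P}\ML}
\newcommand{\Curr}{\mathscr{C}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Thu}{m_{\mathrm{Th}}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Teich}{\mathcal{T}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\e}{\varepsilon}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
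\numberwithin{equation}{section}

\begin{document}

\title[Realizable laminations and curve counting]{Realizable laminations and curve counting\\ for arbitrary representations in $\mathrm{PSL}_2(\CC)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a closed oriented surface of genus at least $2$ and let $\rho$ be a representation of $\pi_1(S)$ in $\mathrm{PSL}_2(\CC)$, not assumed to be discrete or faithful. We prove that $\rho$ realizes all measured laminations in an open set of full Thurston measure, unless $\rho$ is elementary or a pentagon representation in genus $2$. In those two cases it realizes almost none. It follows that Mirzakhani's curve counting theorem extends to the translation lengths of $\rho$, and that Kerckhoff's theorem on the meridians of a handlebody extends to the non-loxodromic simple curves of $\rho$. The proof combines the superharmonicity of the reciprocal energy on Teichm\"uller discs with a Liouville-type inequality on the representation variety.
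\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting}
Let $S$ be a closed, connected, oriented surface of genus $g\geq 2$, with fundamental group $\pi$ and mapping class group $\Mod(S)$. Fix a hyperbolic metric $h$ on $S$. We write $\Curr(S)$ for the space of geodesic currents and $\ML(S)$ for the subspace of measured laminations. The latter carries the Thurston measure $\Thu$, which is homogeneous of degree $N(S)=6g-6$.

Let $G=\mathrm{PSL}_2(\CC)$ act on $\HH^3$. A representation $\rho:\pi\to G$ assigns to each closed curve $\gamma$ the translation length $\ell_\rho(\gamma)$ of $\rho(\gamma)$. This paper describes how $\ell_\rho$ behaves on a typical long curve of given topological type, for every $\rho$.

\subsection{Motivation}
Erlandsson and Mondello \cite{EM} classified the locally finite $\Mod(S)$-invariant ergodic measures on $\Curr(S)$, building on the corresponding theorem for $\ML(S)$ \cite{LM,Ham}. Their motivation was curve counting. For every essential closed curve $\gamma_0$ there is $u(\gamma_0)>0$ such that
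\begin{equation}\label{eq:count}
\frac{1}{L^{N(S)}}\sum_{\gamma\in\Mod(S)\cdot\gamma_0}\delta_{\gamma/L}\ \longrightarrow\ u(\gamma_0)\,\Thu
\qquad\text{as }L\to\infty
\end{equation}
in the weak$^\star$-topology; see \cite{Mir1,Mir2,ES,EPS} and \cite[Section 7.3]{EM}. One can therefore count curves with respect to any length that extends to a continuous positive function on currents. This includes $\ell_\rho$ when $\rho$ is quasi-Fuchsian.

For other representations the method stops. Suppose for instance that $k\neq1$ lies in the kernel of $\rho$. If $w$ does not commute with $k$, the curves $w^nkw^{-n}k$ lie in the kernel and converge projectively to $w$. So $\ell_\rho$ vanishes on a dense set of currents.

For a random closed geodesic one has Furstenberg's theorem \cite{Fu}: if $\rho$ is non-elementary, then $\ell_\rho$ grows linearly with the hyperbolic length (see \cite{DD}). But simple geodesics form a set of zero entropy, to which that theorem does not apply. We show that the conclusion holds for them all the same, with one exceptional family in genus $2$.

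\subsection{Notational conventions}
Mapping classes act on representations on the right, up to conjugation, so that $\ell_{\rho\varphi}(\gamma)=\ell_\rho(\varphi\gamma)$. We identify cones in $\ML(S)\setminus\{0\}$ with subsets of $\PML(S)$. A measured lamination is \emph{maximal} if all its complementary regions are ideal triangles. Its support is then minimal. Almost every measured lamination is maximal and uniquely ergodic \cite{Ma2,Ve}. The letter $C$ denotes constants that depend on $S$ and on auxiliary choices, but never on a representation.

Given $\rho$, choose a Lipschitz equivariant map $f:\tilde S\to\HH^3$. For $v\in T^1S$ let $\tilde v:\RR\to\tilde S$ be a lift of the geodesic tangent to $v$, and set
\[
d_t(v):=d\big(f(\tilde v(0)),f(\tilde v(t))\big).
\]
View a current $c$ as a flow-invariant measure on $T^1S$ of mass $\ell_h(c)$. By subadditivity we can define
\[
\ell_\rho(c):=\lim_{t\to\infty}\frac1t\int d_t\,dc .
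\]
This extends the translation length. Up to normalization, it is the Lyapunov exponent of $\rho$ along $c$.

\begin{defi}[Realized laminations]
A closed flow-invariant set $\Lambda\subset T^1S$ is \emph{realized} by $\rho$ if there are $a,b>0$ such that $d_t(v)\geq at-b$ for all $v\in\Lambda$ and $t\geq0$. A measured lamination is realized if its support is. We denote by $\Omega_\rho$ the interior of the set of nonzero measured laminations realized by $\rho$.
\end{defi}

The definition does not depend on $f$, and $\Omega_{\rho\varphi}=\varphi^{-1}\Omega_\rho$. It says that the flat bundle of $\rho$ is uniformly hyperbolic along the leaves. For a maximal lamination it amounts to the existence of an equivariant pleated surface with that pleating locus \cite{Th,Bo2}.

\begin{defi}[Exceptional representations]
The representation $\rho$ is \emph{elementary} if it fixes a point of $\HH^3\cup\partial\HH^3$ or preserves a geodesic. If $g=2$, then $\pi$ has index two in the group $\langle q_1,\dots,q_6\mid q_i^2,\ q_1\cdots q_6\rangle$ of the hyperelliptic quotient. Following Le Fils \cite{LF}, a non-elementary $\rho$ is a \emph{pentagon representation} if it extends to a representation of this group that kills some $q_i$. We call $\rho$ \emph{exceptional} if it is elementary or a pentagon representation.
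\end{defi}

Pentagon representations do not lift to $\mathrm{SL}_2(\CC)$ \cite{LF}.

\subsection{Known results on realizable laminations}
For discrete faithful representations, the work of Thurston \cite{Th} and Bonahon \cite{Bo1} shows that cusps and ending laminations are the only obstructions to realization. For the Schottky representation of the boundary of a handlebody, the laminations of the Masur domain are realized \cite{Ot}. That domain has full measure by a theorem of Kerckhoff \cite{Ke}, whose proof was completed by Gadre \cite{Ga}. These results rely on the topology of a quotient $3$-manifold.

Without discreteness, the question has mainly been studied for the one-holed torus and the four-holed sphere, where $\PML$ is a circle and trace identities are available. See Bowditch \cite{Bow}, Tan--Wong--Zhang \cite{TWZ}, Cantat \cite{Ca}, Cantat--Dupont--Martin-Baillon \cite{CDM} and Ghazouani--Martin-Baillon \cite{GM}. For closed surfaces, the Schottky pants decompositions of Gallo--Kapovich--Marden \cite{GKM} and Le Fils \cite{LF} yield \emph{some} realized laminations for every non-exceptional $\rho$. We know of no earlier proof that $\Omega_\rho$ is even dense in this generality.

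\subsection{Main results}

\begin{maintheorem}[Almost every lamination is realized]\label{thm:A}
Let $\rho:\pi\to\mathrm{PSL}_2(\CC)$ be a representation.
\begin{itemize}
\item[(i)] If $\rho$ is not exceptional, then the open set $\Omega_\rho$ has full Thurston measure.
\item[(ii)] If $\rho$ is exceptional, then it realizes no maximal measured lamination.
\end{itemize}
\end{maintheorem}

The theorem makes no genericity or Diophantine assumption on $\rho$. It allows us to apply \eqref{eq:count} to the discontinuous function $\ell_\rho$.

\begin{maintheorem}[Counting curves]\label{thm:B}
Let $\rho$ be non-exceptional. Then $\ell_\rho>0$ almost everywhere on $\ML(S)$. For every essential closed curve $\gamma_0$ and every $\kappa>0$,
\[
\lim_{L\to\infty}\frac{\#\{\gamma\in\Mod(S)\cdot\gamma_0\mid \ell_h(\gamma)\leq L,\ \ell_\rho(\gamma)\leq\kappa L\}}{L^{N(S)}}
=u(\gamma_0)\,\Thu\big(\{\ell_h\leq1,\ \ell_\rho\leq\kappa\}\big).
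\]
\end{maintheorem}

The right-hand side tends to $0$ with $\kappa$. So $\ell_\rho$ is comparable to $\ell_h$ on all but an arbitrarily small proportion of the curves of type $\gamma_0$. The bound on $\ell_h$ cannot be dropped, because $\rho$ may kill infinitely many such curves.

A realized closed curve is loxodromic. Hence Theorem \ref{thm:A} gives the following statement, which for the Schottky representation of a handlebody is Kerckhoff's theorem.

\begin{maincor}[Non-loxodromic simple curves]\label{cor:C}
If $\rho$ is not exceptional, then the simple closed curves whose image is trivial, elliptic or parabolic have closure of measure zero in $\PML(S)$.
\end{maincor}

The last consequence concerns the character variety $\mathfrak X=\Hom(\pi,G)/\!\!/G$. Almost every $\Mod(S)$-orbit in $\ML(S)$ is dense \cite{LM}, and orbits in $\mathfrak X$ can be recurrent as well. On the product, typical orbits behave instead like those of the binding currents of \cite{EM}. Write $E_\rho(X)$ for the energy of the $\rho$-equivariant harmonic map on a marked Riemann surface $X$.

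\begin{maincor}[Divergence of orbits]\label{cor:D}
Let $\rho$ be non-exceptional. For $\Thu$-almost every $\lambda$ the following hold.
\begin{itemize}
\item[(i)] The orbit $\{(\varphi^{-1}\lambda,[\rho\varphi])\mid\varphi\in\Mod(S)\}$ meets every compact subset of $\ML(S)\times\mathfrak X$ in a finite set. So its counting measure is locally finite.
\item[(ii)] Along every Teichm\"uller ray $X_t$ with vertical lamination $\lambda$, the quantity $e^{-2t}E_\rho(X_t)$ has a positive finite limit.
\end{itemize}
\end{maincor}

To prove Theorem \ref{thm:A} we code a typical $\lambda$ by a sequence of mapping classes $\Phi_n$ and follow the representations $\rho_n=\rho\Phi_n$. As in Kerckhoff's argument, it is enough to show that $\rho_n$ realizes a definite proportion of all laminations for infinitely many $n$. The difficulty is that $\rho_n$ may approach the exceptional representations, which realize almost none. We rule this out with three ingredients.
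\begin{itemize}
\item The function $1/E_\rho$ is superharmonic on Teichm\"uller discs \cite{To,KWZ}. From this we deduce that the size of $\rho_n$ grows exponentially (Proposition \ref{prop:drift}). The use of such discs is inspired by Forni's work on the Hodge norm \cite{Fo}.
\item We measure the proximity to the bad locus by a \emph{defect}, defined by an invariant ideal. The defect of $\rho_n$ is bounded by a weighted sum of the earlier sizes (Lemma \ref{lemma:liouville}). By exponential growth it is infinitely often comparable to the current size.
\item When the defect is at most a bounded multiple of the size, Thurston's spinning construction gives an open set of realized laminations of definite measure (Proposition \ref{prop:definite}).
\end{itemize}
The argument gives no error term in Theorem \ref{thm:B}, and we do not treat groups of higher rank.

\subsection{Outline of the paper}
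Section \ref{sec:prelim} contains background and the proof of Theorem \ref{thm:A}(ii). Section \ref{sec:growth} proves the exponential growth, and Section \ref{sec:construct} introduces the defect and constructs realized laminations. Theorem \ref{thm:A}(i) is proved in Section \ref{sec:proof}, and its consequences in Section \ref{sec:count}. Three computations are deferred to Appendix \ref{app}.

\section{Representations and laminations}\label{sec:prelim}

\subsection{The size of a representation}
View $S$ as a $4g$-gon with opposite sides identified. The loops $x_1,\dots,x_{2g}$ through the centre and the midpoints of opposite sides generate $\pi$, and any two of them cross once. So $x_i$, $x_ix_j$ and $[x_i,x_j]$ represent simple curves for $i\neq j$. Define the \emph{size} of $\rho$ as
\[
|\rho|:=\inf_{p\in\HH^3}\max_i d(p,\rho(x_i)p).
\]
It is positive if $\rho$ is non-elementary. In that case there is an equivariant map $f$ with Lipschitz constant at most $C|\rho|$: send the vertices of an invariant triangulation to the orbit of an almost minimizing point, and extend by coning.

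For $\varphi\in\Mod(S)$, let $\|\varphi\|$ be the least $k$ such that each of $\varphi$ and $\varphi^{-1}$ is induced by an automorphism that sends the $x_i$ to words of length at most $k$. Then
\[
\|\varphi\|^{-1}|\rho|\leq|\rho\varphi|\leq\|\varphi\|\,|\rho| .
\]

\begin{lemma}[Simple curves detect the size]\label{lemma:detect}
Every non-empty open subset of $\PML(S)$ contains a finite set $\Gamma$ of simple closed curves with the following property. For every $\e>0$ there is $c_\e>0$ such that $\max_{\gamma\in\Gamma}\ell_\rho(\gamma)\geq c_\e|\rho|$ whenever $|\rho|\geq\e$.
\end{lemma}

\begin{proof}
The property is preserved if we move $\Gamma$ by a mapping class. A high power of a suitable pseudo-Anosov class moves any finite set of curves into the given open set. So it is enough to find one such $\Gamma$.

Lifting the $\rho(x_i)$ to $\mathrm{SL}_2(\CC)$ gives a representation of the group of $S$ minus a disc. Resolving self-crossings by the identity $\tr(AB)+\tr(AB^{-1})=\tr A\tr B$, we see that all its traces are integer polynomials in the traces of simple curves. Finitely many of these curves suffice, because the ring of traces is finitely generated. Let $\Gamma$ consist of those that are essential in $S$, together with all $x_i$, $x_ix_j$ and $[x_i,x_j]$.

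Suppose that $|\rho_k|\geq\e$ and $\max_\Gamma\ell_{\rho_k}/|\rho_k|\to0$. If $|\rho_k|\to\infty$, rescaling by $|\rho_k|$ and passing to an ultralimit gives an action on an $\RR$-tree without a global fixed point. All $x_i$ and $x_ix_j$ are elliptic for this action, which contradicts Serre's lemma.

Otherwise, conjugates of a subsequence converge to some $\rho$. We have $|\rho|\geq\e$ by upper semicontinuity, and all curves in $\Gamma$ have trace in $[-2,2]$. If $\rho$ is reducible, its diagonal character is unitary and so $|\rho|=0$. If $\rho$ is irreducible, then it has real traces, so its lift is conjugate into $\mathrm{SU}(2)$ or $\mathrm{SL}_2(\RR)$. In the first case $|\rho|=0$. In the second, some $\rho(x_i)$ is elliptic or parabolic. For such an element $A$ and any $B\in\mathrm{SL}_2(\RR)$ one has $\tr[A,B]\geq2$, with equality only if $B$ fixes the fixed point of $A$ in $\HH^2\cup\partial\HH^2$. So all generators fix this point and $\rho$ is reducible. Each case gives a contradiction.
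\end{proof}

\subsection{Continuity of the length}

\begin{lemma}[Convergence of supports]\label{lemma:support}
Let $\lambda$ be maximal and let $c_k\to\lambda$ in $\Curr(S)$. Suppose that each $c_k$ is a measured lamination or a multiple of a curve in a fixed orbit $\Mod(S)\cdot\gamma_0$. Then every neighbourhood of the support of $\lambda$ in $T^1S$ contains the support of $c_k$ for large $k$.
\end{lemma}

\begin{proof}
Otherwise a subsequence of vectors in the supports of the $c_k$ converges to a vector $v$ that is not tangent to a leaf. The geodesic through $v$ crosses $\lambda$ transversely, since the interior of an ideal triangle contains no complete geodesic. So the support of $c_k$ contains an arc of bounded length whose intersection with $c_k$ is bounded away from zero. This is impossible for a lamination. If $c_k=\gamma_k/L_k$, then $L_k\to\infty$, and so the self-intersection number of $\gamma_k$ diverges. But that number is constant.
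\end{proof}

\begin{lemma}[Stability]\label{lemma:stable}
Let $\Lambda$ be realized by $\rho$, and let $\Lambda'$ be the union of the orbits contained in a small enough closed neighbourhood of $\Lambda$. Then $\Lambda'$ is realized, and $\ell_\rho$ is continuous and positive on the nonzero currents supported in $\Lambda'$.
\end{lemma}

\begin{proof}
The first claim is the local-to-global principle for quasi-geodesics in $\HH^3$, and positivity follows. By the Morse lemma, the cocycle $d_t$ is additive on $\Lambda'$ up to a bounded error $b'$. Hence $|\ell_\rho(c)-\frac1t\int d_t\,dc|\leq b'\ell_h(c)/t$ for all $c$ supported in $\Lambda'$. So $\ell_\rho$ is a locally uniform limit of continuous functions on such currents.
\end{proof}

\subsection{Exceptional representations}

\begin{proof}[Proof of Theorem \ref{thm:A}(ii)]
Suppose that $\rho$ realizes a maximal $\lambda$. Then $f$ is unbounded, and it sends the vertices of each complementary triangle to three distinct points of $\partial\HH^3$. So $\rho$ neither fixes a point of $\HH^3$ nor preserves a geodesic.

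Suppose that $\rho$ fixes $\xi\in\partial\HH^3$, and let $b$ be a Busemann function at $\xi$. The differences of $b\circ f$ are $\pi$-invariant. Some side of a triangle has both endpoints mapped to points other than $\xi$. Along this leaf $b\circ f$ coarsely decreases from $+\infty$ and then coarsely increases to $+\infty$. By minimality, any long segment around the turning point is approximated, modulo $\pi$, by segments arbitrarily far out on the same leaf. There $b\circ f$ is coarsely monotone, a contradiction.

Finally let $\rho$ be a pentagon representation that kills $q_i$. In genus $2$ the hyperelliptic involution preserves every measured lamination. An ideal triangle has no rotation of order two, so the fixed point of $q_i$ in $\tilde S$ lies on a leaf, and $q_i$ reverses this leaf. But $f\circ q_i$ is at bounded distance from $f$. So the image of the leaf is not a quasi-geodesic.
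\end{proof}

\subsection{A coding of the Thurston measure}
Let $\Teich$ be Teichm\"uller space, with base point $X_0=(S,h)$, and let $\QQ\to\Teich$ be the bundle of quadratic differentials of unit area. We write $X(q)$ for the base point of $q$ and $\lambda(q)$ for its vertical lamination. The Teichm\"uller flow $a_t$ is normalized so that the extremal length of $\lambda(q)$ on $X(a_tq)$ is $e^{-2t}$. The \emph{ray} of $q$ is $\{X(a_tq)\mid t\geq0\}$. The Masur--Veech measure $\mu$ on $\QQ$ is invariant under the rotations $r_\theta$, and the preimage of a Thurston-null set under $q\mapsto[\lambda(q)]$ is $\mu$-null.

\begin{prop}[Coding \cite{AGY,AR}]\label{prop:coding}
There are a non-empty open set $\Delta\subset\PML(S)$, a countable set $\WW\subset\Mod(S)$ and a bounded set $B_0\subset\QQ$ of positive measure with the following properties. The normalized image $\nu$ of $\mu|_{B_0}$ under $q\mapsto[\lambda(q)]$ is a probability measure on $\Delta$ in the Thurston class. Moreover:
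\begin{itemize}
\item[(i)] The sets $\varphi\Delta$, for $\varphi\in\WW$, are disjoint subsets of $\Delta$ whose union has full measure. So almost every $\lambda\in\Delta$ has an itinerary $(\varphi_1,\varphi_2,\dots)$, characterized by $\lambda\in\Phi_n\Delta$ with $\Phi_n=\varphi_1\cdots\varphi_n$. The itinerary determines $\lambda$.
\item[(ii)] For every product $\Phi$ of elements of $\WW$ and every Borel set $A\subset\Delta$,
\[
C_0^{-1}\nu(A)\leq\nu(\Phi A)/\nu(\Phi\Delta)\leq C_0\,\nu(A).
\]
\item[(iii)] The sum $\sum_{\varphi\in\WW}\nu(\varphi\Delta)\,e^{\alpha d_\Teich(X_0,\varphi X_0)}$ is finite for some $\alpha>0$.
\item[(iv)] For almost every $q\in B_0$, the points $\Phi_nX_0$ associated to $\lambda(q)$ tend to infinity and lie within distance $C$ of the ray of $q$.
\end{itemize}
\end{prop}

This is the description of the Teichm\"uller flow as a suspension, obtained by Avila--Gou\"ezel--Yoccoz for Abelian differentials and by Avila--Resende for quadratic differentials. We use it in the principal stratum. Those authors construct a relatively compact section whose return time has an exponential moment. Its return map lies over an expanding Markov map with full branches and bounded distortion, defined on a polytope of length parameters. These parameters are weights on a maximal train track, so the polytope is an open set $\Delta\subset\PML(S)$. Once the section is lifted to $\QQ$, each branch is given by a mapping class, and $B_0$ is a flow box over the lifted section.

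We regard $(\Delta,\nu)$ as a probability space, with expectation $\EE$ and filtration $\FF_n=\sigma(\varphi_1,\dots,\varphi_n)$. Given $\rho$, we set
\[
\rho_n:=\rho\Phi_n,\qquad s_n:=|\rho_n|,\qquad s_0:=|\rho| .
\]
By (ii), the law of the future of this process given $\FF_n$ agrees, up to the factor $C_0$, with the law of the process started at $\rho_n$.

\section{Growth along a typical lamination}\label{sec:growth}

Throughout this section $\rho$ is non-elementary.

\subsection{The energy}
For each $X\in\Teich$ there is a unique equivariant harmonic map $\tilde X\to\HH^3$ \cite{Do}, and it minimizes the energy. We have $E_{\rho\varphi}(X)=E_\rho(\varphi X)$ and the standard inequalities
\begin{gather}
E_\rho(X')\leq e^{2d_\Teich(X,X')}E_\rho(X),\label{eq:lip}\\
C^{-1}|\rho|^2\leq E_\rho(X_0)\leq C|\rho|^2,\label{eq:size}\\
\ell_\rho(\gamma)^2\leq 2E_\rho(X)\Ext_X(\gamma)\quad\text{for $\gamma$ simple}.\label{eq:ext}
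\end{gather}
The first follows by composing with a Teichm\"uller map. In the second, the upper bound comes from the Lipschitz map of Section \ref{sec:prelim}, and the lower bound from the gradient estimate for harmonic maps into non-positively curved spaces. The third is the length-area argument on an annulus around $\gamma$.

Applying \eqref{eq:lip} and \eqref{eq:size} to the Fuchsian representation of $h$ gives $\|\varphi\|\leq Ce^{d_\Teich(X_0,\varphi X_0)}$. By Proposition \ref{prop:coding}(ii) and (iii) it follows that
\begin{equation}\label{eq:moment}
\sup_n\EE\big[\|\varphi_n\|^{\alpha}\big]<\infty .
\end{equation}

The next fact is due to Kim--Wan--Zhang \cite{KWZ} and refines a theorem of Toledo \cite{To}. Since we need it for equivariant maps, we include the computation in Appendix \ref{app}.

\begin{prop}[Reciprocal energy]\label{prop:super}
The function $1/E_\rho$ is superharmonic on every Teichm\"uller disc.
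\end{prop}

\begin{lemma}[Maximal inequality]\label{lemma:max}
Let $B\subset\QQ$ be a rotation-invariant Borel set of finite measure. Suppose that $E_\rho(X(q))\geq e_0$ for all $q\in B$. Then, for every $\eta>0$,
\[
\mu\big\{q\in B\ \big|\ \inf_{t\geq0}E_\rho(X(a_tq))<\eta e_0\big\}\leq C\eta\,\mu(B),
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
We may assume $\eta<1$. Fix $q\in B$ and parametrize its Teichm\"uller disc by the unit disc, so that the rays of the $r_\theta q$ are the radii. The function $v=e_0/E_\rho$ is positive and superharmonic, and $v(0)\leq1$. If $K$ is a compact subset of $\{v>1/\eta\}$, the minimum principle shows that the harmonic measure of $K$ seen from $0$ is at most $\eta$. By Hall's lemma \cite{Ha}, the length of the radial projection of $K$ is at most an absolute constant times this harmonic measure. So the set of bad angles has measure at most $C\eta$. Now integrate over $B$.
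\end{proof}

\subsection{Exponential growth of the size}

\begin{lemma}[The size does not collapse]\label{lemma:collapse}
For every $\eta>0$ we have $\nu\{\inf_ns_n<\eta s_0\}\leq C\eta^2$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lemma:max} to the union $B$ of the rotations of $B_0$. By \eqref{eq:lip} and \eqref{eq:size} we can take $e_0=s_0^2/C$. By Proposition \ref{prop:coding}(iv), for almost every $q\in B_0$ and every $n$ the ray of $q$ contains a point where $E_\rho\leq Cs_n^2$.
\end{proof}

\begin{lemma}[A definite chance of growth]\label{lemma:chance}
For all $\e>0$ and $K>1$ there are $n\geq1$ and $p>0$ such that $\nu\{s_n\geq Ks_0\}\geq p$ whenever $s_0\geq\e$.
\end{lemma}

\begin{proof}
Take $\Gamma\subset\Delta$ as in Lemma \ref{lemma:detect}, and let $K'$ be a large number to be chosen. We first attach to each $\gamma\in\Gamma$ some data that do not depend on $\rho$.

Let $q_0\in\QQ$ have vertical lamination proportional to $\gamma$. As $T\to\infty$, the extremal length of $\gamma$ on $X(a_Tq_0)$ tends to $0$. Also, in the Teichm\"uller disc of $q_0$, the visual measure from $X(a_Tq_0)$ concentrates at the endpoint of the ray of $q_0$. So $[\lambda(r_\theta a_Tq_0)]\in\Delta$ for a proportion of angles that tends to $1$. Hence, for $T$ large, the circle through $a_Tq_0$ has a bounded rotation-invariant neighbourhood $B$ such that
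\begin{itemize}
\item[(a)] $\Ext_{X(q)}(\gamma)\leq1/K'$ for all $q\in B$;
\item[(b)] $[\lambda(q)]\in\Delta$ for more than two thirds of the measure of $B$.
\end{itemize}
Two rays with the same maximal, uniquely ergodic vertical lamination are asymptotic \cite{Ma1}. So Proposition \ref{prop:coding}(iv) gives a constant $C_1$, independent of $B$, with the following property: for almost every $q$ as in (b), the point $\Phi_nX_0$ lies within $C_1$ of the ray of $q$ for all large $n$. Choose $n$ so that this holds at time $n$ on a subset $B'\subset B$ of measure at least $\mu(B)/2$. As $\Gamma$ is finite, one $n$ works for all $\gamma\in\Gamma$.

Now let $s_0=|\rho|\geq\e$, and pick $\gamma\in\Gamma$ with $\ell_\rho(\gamma)\geq c_\e s_0$. By (a) and \eqref{eq:ext}, the energy is at least $e_0=K'c_\e^2s_0^2/2$ on the base points of $B$. By Lemma \ref{lemma:max} there is an absolute $\eta_0>0$ such that $E_\rho\geq\eta_0e_0$ along the whole ray of $q$, for all $q$ outside a set of measure $\mu(B)/4$. Hence $s_n^2\geq\eta_0e_0/C$ on a subset of $B'$ of measure at least $\mu(B)/4$. This gives $s_n\geq Ks_0$ there if $K'$ is large enough in terms of $K$ and $\e$. Finally, the image of $\mu|_{B'}$ in $\Delta$ is absolutely continuous with respect to $\nu$. So this event has $\nu$-measure at least some $p>0$ that does not depend on $\rho$.
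\end{proof}

\begin{prop}[Drift]\label{prop:drift}
For every $\e>0$ there is $m\geq1$ such that $\EE[s_0/s_m]\leq1/(2C_0)$ for all non-elementary $\rho$ with $|\rho|\geq\e$.
\end{prop}

\begin{proof}
Let $\eta\in(0,1)$. Apply Lemma \ref{lemma:chance} with $\eta\e$ and $\eta^{-3}$ in place of $\e$ and $K$, and let $n$ and $p$ be the resulting constants. At any time $jn$ with $s_{jn}\geq\eta s_0$, the conditional probability that $s_{(j+1)n}\geq\eta^{-2}s_0$ is at least $p/C_0$. By Lemma \ref{lemma:collapse}, the probability that $s_{jn}<\eta^{-2}s_0$ for all $j\leq J$ is therefore at most $C\eta^2+(1-p/C_0)^J$. Choose $J$ so that the second term is at most $\eta^2$, and set $m=Jn$.

Apply Lemma \ref{lemma:collapse} again, from the first time at which the level $\eta^{-2}s_0$ is reached. This shows that the event $A=\{s_0/s_m>\eta\}$ has probability at most $C\eta^2$. The same lemma gives $\nu\{s_0/s_m>x\}\leq C/x^2$ for all $x>0$. Hence
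\[
\EE[s_0/s_m]\leq\eta+\int_0^\infty\min\{\nu(A),C/x^2\}\,dx\leq C\eta ,
\]
and it is enough to take $\eta$ small.
\end{proof}

\section{Construction of realized laminations}\label{sec:construct}

\subsection{Spinning}
For $A,B\in G$, the commutator $[A,B]$ is a well-defined element of $\mathrm{SL}_2(\CC)$. Its trace is $2$ exactly when $A$ and $B$ have a common fixed point in $\partial\HH^3$. We write $(\cdot\,|\,\cdot)_p$ for the Gromov product at $p$. The following estimate is proved in Appendix \ref{app}.

\begin{lemma}[Overlap of axes]\label{lemma:overlap}
Let $A,B\in G$ have translation length at least $1$, and suppose that both move $p\in\HH^3$ by at most $M$. If $|\tr[A,B]-2|\geq e^{-M}$, then $(A^mp\,|\,B^np)_p\leq CM$ for all integers $m,n$.
\end{lemma}

The next lemma is a uniform version of Thurston's spinning construction \cite{Th}. We denote by $T_\gamma$ the Dehn twist along $\gamma$.

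\begin{lemma}[Spinning]\label{lemma:spin}
Let $\gamma$ be a simple closed curve. There are a non-empty open set $U_\gamma\subset\PML(S)$ of laminations that cross $\gamma$, and a finite set $\mathcal P_\gamma$ of non-commuting pairs in $\pi$, with the following property. For every $R\geq1$ there is $n(R)$ such that, if $\rho$ is non-elementary and
\[
|\rho|\geq1,\qquad \ell_\rho(\gamma)\geq\max\{1,|\rho|/R\},\qquad
|\tr[\rho(y),\rho(z)]-2|\geq e^{-R|\rho|}\ \text{ for all }(y,z)\in\mathcal P_\gamma,
\]
then $T_\gamma^nU_\gamma\subset\Omega_\rho$ for all $n\geq n(R)$.
\end{lemma}

\begin{proof}
Every half-leaf of a maximal lamination crosses $\gamma$. By compactness and Lemma \ref{lemma:support}, such a lamination has a neighbourhood $U_\gamma$ in which every leaf segment of some length $\ell_0$ crosses $\gamma$. Consider the pairs of conjugates of $\gamma^{\pm1}$ whose axes in $\tilde S$ are distinct and at distance at most $\ell_0$. They fall into finitely many conjugacy classes. Let $\mathcal P_\gamma$ be a set of representatives.

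We must show that $\rho T_\gamma^n$ realizes every $\lambda\in U_\gamma$. Let $f$ be $\rho$-equivariant and $C|\rho|$-Lipschitz. To each component $P$ of the complement of the lifts of $\gamma$, the twist associates an element $t_P\in\pi$. If $P$ and $P'$ are adjacent, then $t_{P'}=t_Py^n$, where $y$ is the suitably oriented conjugate of $\gamma^{\pm1}$ whose axis separates them. The map equal to $\rho(t_P)f$ on each $P$ is $\rho T^n_\gamma$-equivariant and locally bounded. So it can be used to test realization.

Let a leaf of $\lambda$ cross the axes of $\dots,y_{j-1},y_j,\dots$ at the points $w_j$. Let $t_j$ be the element associated to the segment $(w_{j-1},w_j)$, so that $t_{j+1}=t_jy_j^n$. Set $p_j=\rho(t_j)f(w_j)$. Applying $\rho(t_j)^{-1}$ takes the points $p_{j-1},p_j,p_{j+1}$ to
\[
A^{-n}f(w_{j-1}),\quad f(w_j),\quad B^nf(w_{j+1}),\qquad\text{where }A=\rho(y_{j-1}),\ B=\rho(y_j).
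\]
The points $f(w_{j\pm1})$, $Af(w_j)$ and $Bf(w_j)$ lie within $C|\rho|$ of $f(w_j)$. Lemma \ref{lemma:overlap} with $M=CR|\rho|$ gives
\[
(p_{j-1}\,|\,p_{j+1})_{p_j}\leq CR|\rho|,\qquad\text{while}\qquad d(p_j,p_{j+1})\geq(n/R-C)|\rho| .
\]
For $n$ large in terms of $R$, each distance exceeds twice each Gromov product by a large constant. The standard lemma on broken geodesics then gives $d(p_i,p_j)\geq|i-j|$. Since $d(w_j,w_{j+1})\leq\ell_0$, the lamination $\lambda$ is realized.
\end{proof}

\subsection{The defect}
Fix a set $\Gamma$ as in Lemma \ref{lemma:detect}. Define a regular, conjugation-invariant function on the affine variety $\Hom(\pi,G)$ by
\[
F(\rho):=\prod_{\gamma\in\Gamma}\ \prod_{(y,z)\in\mathcal P_\gamma}\big(\tr[\rho(y),\rho(z)]-2\big).
\]
Let $\mathcal I$ be the ideal generated by all the functions $\rho\mapsto F(\rho\psi)$ with $\psi\in\Mod(S)$. It is invariant under automorphisms of $\pi$ that preserve the orientation. By Noetherianity it is generated by finitely many functions $F_i(\rho)=F(\rho\psi_i)$. By invariance, the $\psi_i$ may be replaced by $\theta\psi_i$ for any fixed $\theta\in\Mod(S)$. So we can assume that $\psi_i\Gamma\subset\Delta$ for all $i$.

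\begin{defi}[Defect]
The \emph{defect} of $\rho$ is $D(\rho):=\max\{0,-\log\max_i|F_i(\rho)|\}\in[0,\infty]$.
\end{defi}

The invariance of $\mathcal I$ limits how fast the defect can increase. The proof is in Appendix \ref{app}.

\begin{lemma}[Liouville-type inequality]\label{lemma:liouville}
There is $C_2\geq1$ such that, for all $\rho$ and all $\varphi\in\Mod(S)$,
\[
D(\rho\varphi)\leq D(\rho)+C_2\|\varphi\|^{C_2}(1+|\rho\varphi|).
\]
\end{lemma}

The next lemma is the only place where pentagon representations must be excluded. Its proof shows that the orbit of $\rho$ is Zariski dense in a component of the character variety. For $\mathrm{SL}_2$, such results are due to Golsefidy and Tamam \cite{GT}.

\begin{lemma}[Finiteness of the defect]\label{lemma:finite}
If $\rho$ is not exceptional, then $D(\rho)<\infty$.
\end{lemma}

\begin{proof}
Consider the Zariski closure of the set of all conjugates of the $\rho\varphi$, and let $Y$ be an irreducible component of it that contains $\rho$. It is invariant under conjugation and under a power of each Dehn twist. We show that $Y$ contains a non-empty open subset of $\Hom(\pi,G)$.

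For a simple curve $\delta$, let $t_\delta$ be the square of its trace. Suppose that $\delta$ is loxodromic at some point of $Y$. Then this holds on a Zariski dense subset of $Y$. At a point $\sigma$ of that subset, the iterates of any power of $T_\delta$ are Zariski dense in the twist deformation of $\sigma$ along $\delta$ by the torus containing $\sigma(\delta)$. So this deformation lies in $Y$. By Goldman's formula \cite{Go}, the Hamiltonian vector field of $t_\delta$ is then tangent to $Y$ modulo conjugation.

By the theorem of Gallo--Kapovich--Marden \cite{GKM}, as corrected by Le Fils \cite{LF}, a non-exceptional $\rho$ admits a pants decomposition $\gamma_1,\dots,\gamma_{3g-3}$ in which the group of each pair of pants is mapped isomorphically onto a Schottky group. In particular the $\gamma_i$ are loxodromic. Let $\delta_i$ be a simple curve that crosses $\gamma_i$ minimally and misses the other $\gamma_j$. We claim that $t_{\delta_i}$ is not constant along the twist deformation of $\rho$ along $\gamma_i$. Make $\rho(\gamma_i)$ diagonal and twist by $\mathrm{diag}(s,s^{-1})$.
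\begin{itemize}
\item If $\gamma_i$ bounds two different pairs of pants, then $\rho(\delta_i)=xy$, where each of $x$ and $y$ generates a Schottky group together with $\rho(\gamma_i)$. So their off-diagonal entries are nonzero. Up to a constant, the twisted trace is $x_{21}y_{12}s^2+x_{12}y_{21}s^{-2}$.
\item Otherwise the twisted trace is $x_{11}s+x_{22}s^{-1}$, with $x=\rho(\delta_i)$. If it were constant, $x$ would be antidiagonal, and the adjacent pair of pants would have abelian image.
\end{itemize}
This proves the claim. Hence each $\delta_i$ is loxodromic somewhere on $Y$, and the Poisson bracket $\{t_{\gamma_i},t_{\delta_i}\}$ does not vanish identically on $Y$. We also have $\{t_{\gamma_i},t_{\gamma_j}\}=\{t_{\gamma_i},t_{\delta_j}\}=0$ for $i\neq j$. So at a generic point of $Y$ the $6g-6$ Hamiltonian vector fields are independent. Therefore $\dim Y=6g-3$, which is the dimension of $\Hom(\pi,G)$ at its smooth point $\rho$.

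Faithful representations are dense in $\Hom(\pi,G)$ by DeBlois--Kent \cite{DK}, so $Y$ contains one. The function $F$ does not vanish there, because a non-commuting pair in $\pi$ generates a non-solvable group. Hence $F(\rho\varphi)\neq0$ for some $\varphi$, and so $F_i(\rho)\neq0$ for some $i$.
\end{proof}

\begin{prop}[A definite proportion is realized]\label{prop:definite}
There is $s_*\geq1$ with the following property. For every $R$ there is $p(R)>0$ such that $\nu(\Omega_\rho)\geq p(R)$ for all non-elementary $\rho$ with $|\rho|\geq s_*$ and $D(\rho)\leq R|\rho|$.
\end{prop}

\begin{proof}
Choose $i$ with $|F_i(\rho)|\geq e^{-R|\rho|}$ and set $\sigma=\rho\psi_i$. The sizes of $\sigma$ and $\rho$ are comparable. Each factor of $F(\sigma)$ has modulus at most $e^{C|\rho|}$, so each has modulus at least $e^{-(R+C)|\rho|}$. If $s_*$ is large, then $|\sigma|\geq1$, and Lemma \ref{lemma:detect} gives $\gamma\in\Gamma$ with $\ell_\sigma(\gamma)\geq c_1|\sigma|\geq1$.

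By Lemma \ref{lemma:spin}, the open set $\psi_iT_\gamma^nU_\gamma$ is contained in $\Omega_\rho$ for all $n$ larger than a bound that depends only on $R$. Each point of $U_\gamma$ tends to $\gamma$ under $T_\gamma^n$, and $\psi_i\gamma\in\Delta$. So we can fix such an $n$ for which this open set meets $\Delta$, for each of the finitely many pairs $(i,\gamma)$. Let $p(R)$ be the least measure of these sets.
\end{proof}

\section{Almost every lamination is realized}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:A}(i)]
The action of $\Mod(S)$ on $\PML(S)$ is minimal, so the translates of $\Delta$ cover $\PML(S)$. It is therefore enough to show that $\nu(\Omega_\rho)=1$ for every non-exceptional $\rho$.

Fix $0<\e<\min\{1,|\rho|\}$ and let $m$ be given by Proposition \ref{prop:drift}. We observe the process only at multiples of $m$. In other words, we replace $\WW$ by the set of products of $m$ of its elements. This preserves Proposition \ref{prop:coding}(i),(ii) and the bound \eqref{eq:moment}. After this change,
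\[
\EE[s_n/s_{n+1}\mid\FF_n]\leq\tfrac12\qquad\text{on the event }\{s_n\geq\e\}.
\]
Let $\mathcal G$ be the event that $s_n\geq\e$ for all $n$. By Lemma \ref{lemma:collapse}, its probability tends to $1$ as $\e\to0$. So it suffices to prove that almost every point of $\mathcal G$ lies in $\Omega_\rho$.

\emph{The size diverges.} Iterating the last inequality gives
\begin{equation}\label{eq:decay}
\EE[\mathbf 1_{\mathcal G}\,s_j/s_n\mid\FF_j]\leq2^{j-n}\qquad\text{for }0\leq j\leq n .
\end{equation}
Taking $j=0$, we see that $s_n\to\infty$ almost surely on $\mathcal G$.

\emph{The defect is infinitely often comparable to the size.} On $\mathcal G$ we have $1+s_j\leq2s_j/\e$. So Lemma \ref{lemma:liouville} gives
\[
\frac{D(\rho_n)}{s_n}\leq\frac{D(\rho)}{\e}+\frac{2C_2}{\e}\sum_{j=1}^n\|\varphi_j\|^{C_2}\,\frac{s_j}{s_n},
\]
and $D(\rho)$ is finite by Lemma \ref{lemma:finite}. Let $\beta=\min\{1,\alpha/C_2\}$. The function $x\mapsto x^\beta$ is subadditive and concave, and $\varphi_j$ is $\FF_j$-measurable. Hence \eqref{eq:decay} yields
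\[
\EE\Big[\mathbf 1_{\mathcal G}\Big(\frac{D(\rho_n)}{s_n}\Big)^\beta\Big]
\leq\Big(\frac{D(\rho)}{\e}\Big)^\beta+\Big(\frac{2C_2}{\e}\Big)^\beta\sum_{j=1}^n\EE\big[\|\varphi_j\|^{\alpha}\big]\,2^{\beta(j-n)}.
\]
By \eqref{eq:moment} this is bounded independently of $n$. By Fatou's lemma, $\liminf_nD(\rho_n)/s_n<\infty$ almost surely on $\mathcal G$.

\emph{Conclusion.} For almost every $\lambda\in\mathcal G$ there is thus a number $R$ such that $s_n\geq s_*$ and $D(\rho_n)\leq Rs_n$ for infinitely many $n$. At these times Propositions \ref{prop:coding}(ii) and \ref{prop:definite} give
\[
\nu(\Omega_\rho\mid\FF_n)(\lambda)\geq C_0^{-1}\nu(\Omega_{\rho_n})\geq C_0^{-1}p(R).
\]
The itinerary determines $\lambda$. So by L\'evy's zero-one law the left-hand side converges almost surely to $\mathbf 1_{\Omega_\rho}(\lambda)$. This limit must be $1$.
\end{proof}

\section{Counting curves and divergence of orbits}\label{sec:count}

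Let $\rho$ be non-exceptional. Call $\lambda$ \emph{typical} if it is maximal, uniquely ergodic and realized by $\rho$. By Theorem \ref{thm:A}, almost every $\lambda$ is typical. Given $\gamma_0$, let $\mathcal K\subset\Curr(S)$ be the union of $\ML(S)$ and the positive multiples of the curves in $\Mod(S)\cdot\gamma_0$. By Lemmas \ref{lemma:support} and \ref{lemma:stable},
\begin{equation}\label{eq:cont}
\text{$\ell_\rho|_{\mathcal K}$ is continuous and positive at every typical $\lambda$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Positivity is contained in \eqref{eq:cont}. The measures in \eqref{eq:count} are carried by $\mathcal K$, and $\{\ell_h\leq1\}$ is compact. By \eqref{eq:cont}, the boundary in $\mathcal K$ of the set $\{\ell_h\leq1,\ \ell_\rho\leq\kappa\}$ is contained in the union of a null set and the level sets $\{\ell_h=1\}$ and $\{\ell_\rho=\kappa\}$. These level sets are null because $\Thu$ is homogeneous. So the measures of this set converge, which is the assertion.
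\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
A simple closed curve in $\Omega_\rho$ is loxodromic. So the curves in question lie in the complement of $\Omega_\rho$, which is closed and null.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
Let $\lambda$ be typical.

(i) Suppose that the $\varphi_k$ are distinct and that $\varphi_k^{-1}\lambda$ is bounded. After passing to a subsequence, some simple curve $\gamma$ in a fixed finite filling system has $L_k:=\ell_h(\varphi_k\gamma)\to\infty$. The intersection numbers $\iota(\varphi_k\gamma,\lambda)=\iota(\gamma,\varphi_k^{-1}\lambda)$ are bounded. So every limit of $\varphi_k\gamma/L_k$ has zero intersection with $\lambda$, and is therefore a positive multiple of $\lambda$. By \eqref{eq:cont} we get $\ell_{\rho\varphi_k}(\gamma)=\ell_\rho(\varphi_k\gamma)\to\infty$. Hence $[\rho\varphi_k]$ is unbounded in $\mathfrak X$.

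(ii) By \eqref{eq:lip}, the function $e^{-2t}E_\rho(X_t)$ is non-increasing. Approximate $\lambda$ by weighted simple curves. By \eqref{eq:cont} and the continuity of extremal length, \eqref{eq:ext} passes to the limit:
\[
\ell_\rho(\lambda)^2\leq2E_\rho(X_t)\Ext_{X_t}(\lambda).
\]
The left-hand side is positive, and $\Ext_{X_t}(\lambda)$ is a constant multiple of $e^{-2t}$. So the limit is positive.
\end{proof}

\appendix
\renewcommand{\thesection}{\Roman{section}}

\section{Estimates}\label{app}

\subsection{The proof of Proposition \ref{prop:super}}
We follow the Siu--Sampson computation used in \cite{To,KWZ}. Consider the holomorphic family of Riemann surfaces over a Teichm\"uller disc. Take local holomorphic coordinates $(z,t)$, where $t$ is the coordinate on the disc. Since $\rho$ is non-elementary, the Jacobi operator of each harmonic map is invertible. So the harmonic maps on the fibres form a smooth equivariant map $f$ on the universal cover of the family (see \cite{EL}).

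Subscripts on $f$ denote covariant derivatives, and $\langle\cdot,\cdot\rangle$ is the complex bilinear extension of the metric of $\HH^3$. Harmonicity reads $f_{z\bar z}=0$, and $f_{t\bar z}$ is the conjugate of $f_{z\bar t}$. Up to a constant factor, $E=E_\rho$ is the fibre integral of the $(1,1)$-form $\Theta$ with coefficients $\Theta_{j\bar k}=\langle f_j,f_{\bar k}\rangle$. The relevant coefficients of $\bar\partial\Theta$ are
\begin{align*}
P&:=\partial_{\bar t}\Theta_{z\bar z}-\partial_{\bar z}\Theta_{z\bar t}=\langle f_{z\bar t},f_{\bar z}\rangle,\\
Q&:=\partial_{\bar t}\Theta_{t\bar z}-\partial_{\bar z}\Theta_{t\bar t}=\langle f_{t\bar t},f_{\bar z}\rangle-\langle f_{t\bar z},f_{\bar t}\rangle .
\end{align*}
The coefficient of $\partial\bar\partial\Theta$ is
\begin{align*}
\partial_tP-\partial_zQ
&=2|f_{z\bar t}|^2+\langle(\nabla_t\nabla_z-\nabla_z\nabla_t)f_{\bar t},f_{\bar z}\rangle+\langle(\nabla_z\nabla_t-\nabla_t\nabla_z)f_{\bar z},f_{\bar t}\rangle\\
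&=2|f_{z\bar t}|^2+2|f_z\wedge f_t|^2,
\end{align*}
where the last equality holds because the curvature is $-1$. Fibre integration commutes with $\partial$ and $\bar\partial$. Writing $\|\cdot\|$ for the $L^2$-norm on a fibre, we obtain
\[
E_{t\bar t}\geq2\|f_{z\bar t}\|^2,\qquad |E_{\bar t}|^2\leq E\,\|f_{z\bar t}\|^2,
\]
the second by the Cauchy--Schwarz inequality. Hence $(1/E)_{t\bar t}=(2|E_{\bar t}|^2-EE_{t\bar t})/E^3\leq0$. \qed

\subsection{The proof of Lemma \ref{lemma:overlap}}
The hypotheses force $M\geq1$, and they imply that both axes pass within $CM$ of $p$. Let $a^\pm$ and $b^\pm$ be the fixed points of $A$ and $B$, and let $\zeta^{\pm1}$ and $\omega^{\pm1}$ be their eigenvalues. Write $|x,y|=e^{-(x|y)_p}\leq1$ for the chordal distance on $\partial\HH^3$ seen from $p$. Diagonalizing $A$, one finds
\[
|\tr[A,B]-2|=|\zeta-\zeta^{-1}|^2\,|\omega-\omega^{-1}|^2\,
\frac{|a^+,b^+|\,|a^+,b^-|\,|a^-,b^+|\,|a^-,b^-|}{|a^+,a^-|^2\,|b^+,b^-|^2}.
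\]
The first two factors are at most $e^{CM}$, and the denominator is at least $e^{-CM}$. So all four Gromov products $(a^\pm|b^\pm)_p$ are at most $CM$. Each point $A^mp$ lies within $CM$ of a ray from $p$ to $a^+$ or $a^-$, and likewise for $B$. The claim follows. \qed

\subsection{The proof of Lemma \ref{lemma:liouville}}
Identify $G$ with $\mathrm{SO}(3,\CC)$. The matrix entries of the $\sigma(x_i)$ embed $\Hom(\pi,G)$ in $\CC^k$, with $k=18g$. Let $\mathcal J$ be the preimage of $\mathcal I$ in the polynomial ring, and let $P_1,\dots,P_l$ be a monic Gr\"obner basis of $\mathcal J$ for a graded monomial order. For a polynomial $P$, let $\|P\|_1$ be the sum of the moduli of its coefficients.

Let $P\in\mathcal J$ have degree at most $e$. The division algorithm lowers the leading monomial at each step, so it stops after at most $(e+1)^k$ steps. Each step multiplies the norm of the remainder by at most $1+\max_j\|P_j\|_1$. Hence
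\begin{equation}\label{eq:division}
P=\sum_jQ_jP_j,\qquad\deg Q_j\leq e,\qquad\|Q_j\|_1\leq C^{(e+1)^k}\|P\|_1 .
\end{equation}

The function $\sigma\mapsto F_i(\sigma\varphi^{-1})$ lies in $\mathcal I$. It is obtained by substituting words of length at most $\|\varphi\|$ into a fixed polynomial. Since inversion in $\mathrm{SO}(3,\CC)$ is transposition, it is represented by some $P\in\mathcal J$ with $\deg P\leq C\|\varphi\|$ and $\|P\|_1\leq e^{C\|\varphi\|}$.

Now evaluate $P$ at a conjugate $\sigma$ of $\rho\varphi$ whose generators move the base point of $\HH^3$ by at most $|\sigma|+1$. The coordinates of $\sigma$ have modulus at most $e^{C(1+|\sigma|)}$. On $\Hom(\pi,G)$, each $P_j$ is a fixed polynomial combination of the $F_{i'}$. So $|P_j(\sigma)|\leq e^{C(1+|\sigma|)}\max_{i'}|F_{i'}(\sigma)|$. Together with \eqref{eq:division}, this gives
\[
|F_i(\rho)|=|P(\sigma)|\leq\exp\big(C\|\varphi\|^{k}(1+|\rho\varphi|)\big)\,\max_{i'}|F_{i'}(\rho\varphi)| .
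\]
Taking the maximum over $i$ and then logarithms proves the lemma. \qed

\end{document}
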